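\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\bbA}{\mathbb{A}}\newcommand{\bbC}{\mathbb{C}}\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbF}{\mathbb{F}}\newcommand{\bbG}{\mathbb{G}}\newcommand{\bbH}{\mathbb{H}}
\newcommand{\bbI}{\mathbb{I}}\newcommand{\bbN}{\mathbb{N}}\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbR}{\mathbb{R}}\newcommand{\bbT}{\mathbb{T}}\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}\newcommand{\cG}{\mathcal{G}}\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}\newcommand{\cN}{\mathcal{N}}\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}\newcommand{\cQ}{\mathcal{Q}}\newcommand{\cS}{\mathcal{S}}
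\newcommand{\cU}{\mathcal{U}}\newcommand{\cV}{\mathcal{V}}\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fp}{\mathfrak{p}}\newcommand{\fg}{\mathfrak{g}}\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fK}{\mathfrak{K}}\newcommand{\fZ}{\mathfrak{Z}}
\newcommand{\Fl}{\mathcal{F}\ell}\newcommand{\Bun}{\mathrm{Bun}}\newcommand{\Ig}{\mathrm{Ig}}
\newcommand{\Sh}{\mathrm{Sh}}\newcommand{\sM}{\mathsf{M}}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\Tam}{Tam}

\title[Shimura varieties of Hodge type at arbitrary primes]{On the cohomology of Shimura varieties of Hodge type\\ at arbitrary primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend Kottwitz's stable trace formula for the compactly supported cohomology of a Shimura variety from the primes of good reduction to all primes. The Shimura datum is of Hodge type with simply connected derived group. The prime $p$, the local group, the level and the Hecke operator at $p$ are arbitrary. For each endoscopic group, the test function at $p$ is the transfer of the Hecke operator convolved with an explicit element of the stable Bernstein center. This is the formula predicted by the conjectures of Haines--Kottwitz and Scholze--Shin, with the $L$-parameters of Fargues--Scholze in place of the conjectural local Langlands correspondence.
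\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
At a prime of good reduction, the trace of Frobenius on the cohomology of a Shimura variety is a sum of stable trace formulas for the endoscopic groups. This was conjectured by Kottwitz \cite{Ko90}, and for data of abelian type it is a theorem of Kisin, Shin and Zhu \cite{KSZ}. This paper is about the remaining primes, where the level is arbitrary and the group may be ramified or fail to be quasi-split. Haines and Kottwitz \cite{Ha14}, and Scholze and Shin \cite{SS}, predicted that the formula keeps its shape there, with the spherical test function replaced by an element of the stable Bernstein center. We prove the resulting formula, with all of its endoscopic terms, for Shimura data of Hodge type whose derived group is simply connected.

\subsection{Main results}
Let $(\bbG,X)$ be a Shimura datum of Hodge type with $\bbG_{\rm der}$ simply connected. Examples are the Siegel data, the PEL data of types A and C, and the $\mathrm{GSpin}$ data. Let $\bbE$ be the reflex field, $\mu$ the Hodge cocharacter and $d=\dim X$. Fix a prime $\ell$, an isomorphism $\bar\bbQ_\ell\cong\bbC$ and an irreducible algebraic representation $\xi$ of $\bbG$, and put
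\[H^*_\xi=\sum_i(-1)^i\varinjlim_K H^i_c(\Sh_K\otimes_\bbE\bar\bbQ,\mathcal F_\xi).\]
Let $p\ne\ell$ be any prime and $\fp$ a place of $\bbE$ above it. An element $\tau\in W_{\bbE_\fp}$ has \emph{degree} $n$ if it induces the geometric $p^n$-Frobenius on $\bar\bbF_p$, and then $|\tau|=p^{-n}$.

Let $(\bbH,s,\eta)$ be an elliptic endoscopic triple for $\bbG$, with $\eta:{}^L\bbH\to{}^L\bbG$, and let $H=\bbH_{\bbQ_p}$. Fargues and Scholze \cite{FS} attach a semisimple parameter $\varphi_\pi$ to each irreducible smooth representation $\pi$ of $H(\bbQ_p)$. We let $z^H_\tau$ be the element of the Bernstein center of $H(\bbQ_p)$ which acts on $\pi$ by
\begin{equation}\label{eq:zH}
z_\tau^H(\pi)=\tr r_{-\mu}\bigl(s\cdot\eta(\varphi_\pi(\tau))\bigr).
\end{equation}
It is stable by a theorem of Hansen \cite{Han}. The other ingredients are those of \cite[\S7]{Ko90}: the constant $\iota(\bbG,\bbH)$, the function $f_\infty^H$ attached to $\xi$, the Langlands--Shelstad transfer $f\mapsto f^H$, and the elliptic $(\bbG,\bbH)$-regular part $ST_e^\bbH$ of the stable trace formula.

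\begin{thm}\label{thm:main}
Let $f=f_pf^p\in C_c^\infty(\bbG(\bbA_f))$. For every $\tau\in W_{\bbE_\fp}$ of sufficiently large degree,
\[\Tr(\tau\times f\,|\,H^*_\xi)=|\tau|^{-d/2}\sum_{(\bbH,s,\eta)}\iota(\bbG,\bbH)\,ST_e^\bbH\bigl((z^H_\tau*f_p^H)\,f^{p,H}f_\infty^H\bigr).\]
\end{thm}

Nothing is assumed about $p$, about $\bbG_{\bbQ_p}$, or about the level and support of $f_p$. The restriction on the degree is already present at good primes. The traces in the theorem determine $H_\xi^*$ in the Grothendieck group of $\bbG(\bbA_f)\times W_{\bbE_\fp}$.

When $f_p$ is the unit of a hyperspecial Hecke algebra, Theorem \ref{thm:main} is the result of \cite{KSZ}, which we use. At deeper level, Scholze \cite{Sch} expressed the trace through test functions $\phi_{\tau,h}$ defined by deformation spaces of $p$-divisible groups. Youcis \cite{You} extended this to data of abelian type with $\bbG_{\bbQ_p}$ unramified. The difficulty is to identify the transfers of such test functions. Scholze and Shin \cite{SS} did this when $\bbG_{\bbQ_p}$ is a product of Weil restrictions of general linear groups. Chi and Haines \cite{CH} treated the inner forms of these groups for Kottwitz's simple Shimura varieties, which have no endoscopic terms. They also mention forthcoming work of Haines, Zhou and Zhu at parahoric level. In another direction, Daniels, van Hoften, Kim and Zhang \cite{DHKZ1,DHKZ2} used Igusa stacks to prove a weak compatibility of the cohomology with $r_{-\mu}\circ\varphi_{\pi_p}$. It concerns irreducible constituents, and gives an equality under multiplicity one hypotheses.

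Averaging over inertia gives the semisimple Lefschetz numbers that define the semisimple local zeta factor. We obtain them in the stabilized form to which the test function conjecture and the transfer conjecture of \cite{Ha14} lead.

\begin{cor}\label{cor:ss}
Let $\Phi\in W_{\bbE_\fp}$ be a geometric Frobenius element. For large $j$, the semisimple trace $\Tr^{\rm ss}(\Phi^j\times f\,|\,H^*_\xi)$ is given by the formula of Theorem \ref{thm:main} for $\tau=\Phi^j$, with the trace in \eqref{eq:zH} taken on the inertia invariants of $r_{-\mu}\circ\eta\circ\varphi_\pi$.
\end{cor}

Without endoscopy the formula has a direct spectral meaning. The next statement is the main theorem of \cite{CH} with two restrictions removed: the places above $p$ need not split in the CM field, and the identity holds for all of $\bbG(\bbQ_p)$ instead of a parahoric subgroup.

\begin{cor}\label{cor:simple}
Let $(\bbG,X)$ be one of the simple Shimura data of \cite{Ko92a}, with $d>0$, and let $a(\pi_f)$ be the integers defined there. For every $\fp\nmid\ell$ we have, in the Grothendieck group of $\bbG(\bbA_f)\times W_{\bbE_\fp}$,
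\[H^*_\xi=\sum_{\pi_f}a(\pi_f)\,\pi_f\otimes(r_{-\mu}\circ\varphi_{\pi_p}|_{W_{\bbE_\fp}})|\cdot|^{-d/2}.\]
\end{cor}

Theorem \ref{thm:main} rests on two local results. Put $G=\bbG_{\bbQ_p}$. For each $b\in B(G,-\mu)$, the action of $\tau\times f_p$ on the cohomology of the local Shimura variety defines a test function $\psi_b(\tau,f_p)$ on the $\sigma$-centralizer $G_b(\bbQ_p)$. These functions play the role of $\phi_{\tau,h}$, and they are defined for all $f_p$. The first result is their version of the vanishing property conjectured by Rapoport \cite{Rap} and proved in \cite{CH} for inner forms of general linear groups. It holds for every reductive group $G$ and every minuscule $\mu$.

\begin{thm}\label{thm:vanishing-intro}
If a semisimple element $\epsilon\in G_b(\bbQ_p)$ is not geometrically conjugate to an element of $G(\bbQ_p)$, then $O_\epsilon(\psi_b(\tau,f_p))=0$.
\end{thm}

Because of this, the $\psi_b(\tau,f_p)$ have a joint transfer $(f_p)^H_\tau$ to each endoscopic group. The second result identifies it.

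\begin{thm}\label{thm:matching-intro}
Let $(\bbH,s,\eta)$ be a relevant triple \textup{(}\S\ref{sec:stab}\textup{)}, and suppose that $\bbH$ satisfies weak approximation. For all $\tau$ and $f_p$, the functions $(f_p)^H_\tau$ and $z_\tau^H*f_p^H$ have the same stable orbital integrals.
\end{thm}

Without weak approximation we prove the identity on an open set containing every class that enters the trace formula; see Theorem \ref{thm:matching}. Theorem \ref{thm:matching-intro} is the analogue for $\psi_b$ of the conjecture of \cite[\S7]{SS}. On the spectral side it is an endoscopic averaging formula of the kind derived in \cite{BM} under assumptions on the Langlands correspondence. We do not compare $\psi_b$ with $\phi_{\tau,h}$ itself, and we do not treat intersection cohomology or the monodromy operator. The endoscopic classification of representations is not used.

\subsection{Strategy of proof}
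Mantovan's formula writes $\Tr(\tau\times f\,|\,H^*_\xi)$ as a sum of traces of the $\psi_b$ on Igusa varieties. We count the fixed points on these varieties in characteristic zero, which avoids the Langlands--Rapoport conjecture. A sharper form of Theorem \ref{thm:vanishing-intro} says that each torus which contributes fixes a point of the Hodge--Tate flag variety. The fixed points in the fiber over that point are special points, and the complex uniformization counts them. This gives Theorem \ref{thm:main} with $(f_p)_\tau^H$ in place of $z^H_\tau*f_p^H$.

The identification of $(f_p)_\tau^H$ has two steps. First let $G$ be quasi-split and $H=G$. We show locally that, on the graded pieces of the filtration by Levi subgroups, $f\mapsto f^G_\tau$ differs from convolution by $z_\tau^G$ by a nilpotent operator. The formula at good primes and the Chebotarev density theorem show that the stable characters coming from automorphic forms are exact eigenvectors. This removes the nilpotent part.

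For general $\bbH$, the restriction of $r_{-\mu}$ to $\hat\bbH$ is a sum of minuscule representations. We realize each summand on an auxiliary Shimura variety of Hodge type, whose group is quasi-split at all primes but one. By the first step, for suitable $f$ each term on the right of Theorem \ref{thm:main} is the restriction of a single continuous function on $\mathrm{Gal}(\bar\bbQ/\bbE)$. A second use of Chebotarev's theorem then carries the formula from the good primes to $p$.

Several ideas are taken from earlier work. The use of good primes to determine a local test function comes from \cite{HT,Sh12,SS,CH}. The stabilization at $p$ follows Shin \cite{Sh10}; see also \cite{BMS}. Special points are produced from torus-fixed points as in \cite{Kis}. The link between stability and Hecke operators on $\Bun_G$ is due to Fu \cite{Fu} and Hansen \cite{Han}, who build on \cite{HKW}.

\subsection{Organization of the article}
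Section \ref{sec:local} recalls some harmonic analysis and studies the Weil group action on Hecke operators, modulo induced representations. In \S\ref{sec:test} we define the test functions, prove their descent and vanishing properties, and construct their transfers. In \S\ref{sec:global} we count points, stabilize, and deduce the global results from Theorem \ref{thm:matching}. That theorem is proved in \S\ref{sec:proof}.

\subsection{Notations}
Groups over $\bbQ$ are written $\bbG,\bbH,\bbT$, and groups over $F=\bbQ_p$ are written $G,H,T$. We put $\Gamma=\mathrm{Gal}(\bar F/F)$, $k=\bar\bbF_p$, and let $C$ be the completion of $\bar F$. The split center of $G$ is $A_G$, the Weyl discriminant is $D^G$, the Kottwitz sign is $e(\cdot)$, and Tamagawa numbers are written $\Tam(\cdot)$. A \emph{normalized} orbital integral is one multiplied by $|D^G|^{1/2}$.

Class field theory sends uniformizers to geometric Frobenius elements. All $L$-parameters and transfer factors are normalized accordingly, and canonical models are as in \cite{KSZ}. Transfer factors $\Delta$ omit the term $\Delta_{IV}$, and satisfy $\Delta(\gamma_H,\gamma')=\langle\mathrm{inv}(\gamma,\gamma'),s\rangle\Delta(\gamma_H,\gamma)$. The triples that contribute have $s^2\in Z(\hat\bbG)$, so the choice of sign in this rule does not matter.

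\section{Local harmonic analysis and Hecke operators}\label{sec:local}
In this section and the next, $G$ is any connected reductive group over $F$.

\subsection{Orbital integrals and characters}
Let $\cI(G)$ be the quotient of $C_c^\infty(G(F))$ by the functions whose strongly regular orbital integrals vanish. Define $S\cI(G)$ in the same way using stable orbital integrals. Let $F_i\cI(G)$ and $F_iS\cI(G)$ consist of the classes whose integrals vanish on all maximal tori of split rank $>i$. For $i=\dim A_G$ these are the cuspidal subspaces $\cI_{\rm cusp}(G)$ and $S\cI_{\rm cusp}(G)$.

Let $K(G)$ be the complex vector space of virtual characters of finite length. An \emph{admissible virtual character} is a sum $\sum a_\pi\tr\pi$ in which only finitely many $\pi$ with $a_\pi\neq0$ have fixed vectors under any given compact open subgroup. We use the following standard facts.

\begin{itemize}
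\item[(H1)] Characters separate $\cI(G)$ \cite{Kaz}. For a parabolic $P=MN$, normalized induction $i_M^G$ and the normalized Jacquet functor $r_P$ have transposes $f\mapsto f_M$ and ${}^tr_P$ \cite{BDK}. The normalized orbital integrals of $f$ and $f_M$ agree at the $G$-regular elements of $M$. Suppose that $\phi$ is supported on the set of $m\in M(F)$ whose eigenvalues on $\mathrm{Lie}\,N$ have absolute value $<1$. Then ${}^tr_P\phi$ and $\phi$ have the same normalized orbital integrals on this set, and those of ${}^tr_P\phi$ vanish off its conjugates \cite{Cas}.
\item[(H2)] Let $G$ be quasi-split. The stable elements of $K(G)$ separate $S\cI(G)$. They are preserved by induction and Jacquet functors, and they transfer to virtual characters of the inner forms of $G$. A virtual character which is stable on the elliptic set agrees there with a stable one. The map $F_i\cI(G)\to F_iS\cI(G)$ is onto. See \cite{Ar96} and \cite[I.4, XI]{MW}.
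\item[(H3)] Let $\epsilon$ be semisimple and $T$ an elliptic maximal torus of its connected centralizer. If $O_\epsilon(\phi)\ne0$, then $O_t(\phi)\neq0$ for some strongly regular $t\in T(F)$ arbitrarily close to $\epsilon$. The same holds for stable orbital integrals. See \cite{Ro81} and \cite[\S3]{Ko88}.
\end{itemize}

An \emph{exponential polynomial} is a vector-valued function on $\bbZ$ which is a finite sum of functions $n\mapsto n^ja^nv$ with $a\neq0$. If it vanishes for large $n$, it vanishes identically.

\subsection{The spectral Bernstein center}\label{sec:center}
Let $\fZ(G)$ be the ring of regular functions on the variety of semisimple $L$-parameters. It maps to the Bernstein center, with $z$ acting on $\pi$ by $z(\varphi_\pi)$. The map $\pi\mapsto\varphi_\pi$ is compatible with class field theory, twists, contragredients, products, parabolic induction, and homomorphisms inducing an isomorphism of adjoint groups \cite[Theorem I.9.6]{FS}. By \cite[Theorems 1.1 and 1.4]{Han}, convolution by $\fZ(G)$ descends to $S\cI(G)$. Moreover, if $G$ is quasi-split and $b$ is basic, it commutes with the transfer $\cI(G_b)\to S\cI(G)$.

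\subsection{Semisimple elements and isocrystals}\label{sec:isoc}
For $b\in G(\breve F)$, let $\nu_b$ be the slope cocharacter and $\cE_b$ the associated $G$-bundle on the Fargues--Fontaine curve. Its Harder--Narasimhan slopes are given by $-\nu_b$. Decompose $\fg=\fg_{<0}\oplus\fg_0\oplus\fg_{>0}$ under $\nu_b$ and put
\[\delta_b(g)=|\det(g\,|\,\fg_{<0})|,\qquad g\in G_b(F).\]
An element $\epsilon\in G_b(F)$ is \emph{acceptable} if its eigenvalues on $\fg_{>0}$ have absolute value $<1$. In that case
\begin{equation}\label{eq:disc}
|D^G(\epsilon)|=\delta_b(\epsilon)\,|D^{G_b}(\epsilon)|.
\end{equation}
For a sufficiently divisible integer $r>0$, let $a_b=(r\nu_b)(p)$. This element is central in $G_b(F)$, and its large powers move any compact set into the acceptable set.

Let $\gamma\in G(F)$ be semisimple with connected centralizer $I$, and let $\beta\in B(I)_{\rm bas}=X^*(Z(\hat I)^\Gamma)$. A representative $b\in I(\breve F)$ of $\beta$ makes $\gamma$ into an element $\epsilon\in G_b(F)$ with centralizer $I_\beta$. By Steinberg's theorem, this identifies $B(I)_{\rm bas}$ with the set of classes of pairs $(b,\epsilon)$ such that $\epsilon$ is geometrically conjugate to $\gamma$ and its centralizer in $G$ commutes with $\nu_b$. The last condition is automatic if $\epsilon$ is acceptable or regular. For a torus we have $B(T)=X_*(T)_\Gamma$.

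\subsection{Hecke operators on elliptic characters}
Assume in this subsection that $G$ is quasi-split. For basic $b$, let $\bar K(G_b)$ be the space of restrictions of virtual characters to the regular elliptic set. It is the quotient of $K(G_b)$ by the properly induced representations \cite[Theorem C.1.1]{HKW}. Let $\hat\cK=\prod_{b\ \rm basic}\bar K(G_b)$. By \S\ref{sec:isoc}, an element $\Theta\in\hat\cK$ is a function $\Theta(\gamma,\beta)$ of a strongly regular elliptic $\gamma\in G(F)$, with centralizer $T$, and of $\beta\in B(T)$. Let $\cS\subset\hat\cK$ consist of the functions independent of $\beta$. By (H2), projection to $b=1$ identifies $\cS$ with the space of restrictions of stable virtual characters of $G(F)$.

For a representation $W$ of $\hat G$, let $T_W$ be the Hecke operator on $D_{\rm lis}(\Bun_G,\bar\bbQ_\ell)$. In Euler characteristics we count the summand of highest weight $\lambda$ with the extra sign $(-1)^{\langle2\rho,\lambda\rangle}$, which cancels the perverse shift. Let $E/F$ be finite, let $V$ be an $n$-dimensional representation of $\hat G\rtimes W_E$ trivial on a finite index open subgroup of $W_E$, and let $\tau\in W_E$. Define $z_\tau\in\fZ(G)$ by $z_\tau(\varphi)=\tr(\varphi(\tau)|V)$.

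\begin{prop}\label{prop:nilp}
The formula $(t_\tau\Theta)_{b'}=\sum_{b\ \rm basic}\tr(\tau\,|\,i_{b'}^*T_Vi_{b!}\Theta_b)$ defines an operator $t_\tau$ on $\hat\cK$ commuting with $\fZ(G)$. It preserves $\cS$, and $(t_\tau-z_\tau)^{n!}=0$ on $\cS$.
\end{prop}

\begin{proof}
Let $\cK=\bigoplus_{b\in B(G)}K(G_b)$. Through $i_{b!}$, this is the complexified Grothendieck group of the objects that are compact and universally locally acyclic. Hecke operators preserve these objects \cite[Theorem IX.2.2]{FS}. Under the spectral action \cite[\S X.1]{FS}, $T_W$ is the action of a vector bundle $\cW$ on the stack of parameters, so each $u\in\mathrm{End}(\cW)$ acts on $T_W$. Using generalized eigenspaces, define
\[t(W,u)[A]=\sum_a a\,[(T_WA)_{u=a}].\]
On characters this is the trace of $u$. Hence it is linear in $u$, and
\[t(W,vw)=t(W',wv),\qquad t(W\otimes W',u\otimes u')=t(W,u)\,t(W',u')\]
for $w:\cW\to\cW'$ and $v:\cW'\to\cW$. In particular all these operators commute. For trivial $W$ they give the action of $\fZ(G)$.

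\emph{Step 1.} Let $\cN\subset\cK$ be spanned by the $i_{b!}\rho$ with $b$ non-basic or $\rho$ properly induced. We claim that $t(W,u)\cN\subset\cN$. Each generator lies in a family $i_{b!}\rho_\chi$, where $\chi$ runs over a torus of unramified characters of dimension $>\dim A_G$. Let $b'$ be basic and let $\phi$ be a function on $G_{b'}(F)$ with regular elliptic support. The trace of $u\times\phi$ on $i_{b'}^*T_Wi_{b!}\rho_\chi$ is a regular function of $\chi$, because the cohomology of shtuka spaces at finite level is a perfect complex of $G_b(F)$-representations \cite[\S IX.3]{FS}. Up to unramified twist, only finitely many irreducible representations have nonzero trace on $\phi$ \cite{BDK}. Their parameters form a set of dimension at most $\dim A_G$. On the other hand, every constituent of $i_{b'}^*T_Wi_{b!}\rho_\chi$ has the parameter of $i_{b!}\rho_\chi$, and this parameter determines $\chi$ up to finite ambiguity \cite[\S IX.7]{FS}. So the trace vanishes for generic $\chi$, hence for all $\chi$. This proves the claim.

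Thus the $t(W,u)$ act on $\cK/\cN=\bigoplus_{b\ \rm basic}\bar K(G_b)$. They shift the Kottwitz invariant by a finite set, so they extend to $\hat\cK$. We have $t_\tau=t(V,\tau)$.

\emph{Step 2.} The character formula of \cite[Theorem 6.5.2]{HKW} reads
\[(t(W,1)\Theta)(\gamma,\beta)=\sum_{\lambda\in X_*(T)}\dim W[\lambda]\;\Theta(\gamma,\beta+\lambda).\]
The functions $\tr(\cdot|W)-\dim W$ generate the augmentation ideal of $\bbC[B(T)]=\cO(\hat T^\Gamma)$. Indeed, their only common zero is $1$. The one-dimensional $W$ supply local coordinates there, since $T$ is elliptic and so $(\hat T^\Gamma)^\circ\subset Z(\hat G)^\circ$. Therefore $\cS$ is the joint kernel of the operators $t(W,1)-\dim W$, and every $t(W,u)$ preserves it.

\emph{Step 3.} We may now work on the part of $\cS$ with a given parameter $\varphi$. Let $\mathfrak m\subset\fZ(G)$ be its maximal ideal. Elements of $\mathfrak m\,\mathrm{End}(\cW)$ act nilpotently, and taking $\hat G$-invariants is exact. So $t(W,u)$ depends only on the restriction of $u$ to the closed substack defined by $\mathfrak m$. On this substack $\tau\in\mathrm{End}(\cV)$ has a constant characteristic polynomial $\prod_a(x-a)^{m_a}$. Hence $\cV$ splits there into generalized eigenbundles of ranks $m_a$, with projectors $e_a\in\bbC[\tau]$. Put
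\[P_a(x)=\sum_{j=0}^{m_a}t(\wedge^jV,\wedge^je_a)\,x^j.\]
The formula for the exterior powers of a direct sum gives, on $\cS$,
\[\prod_aP_a(x)=\sum_jt(\wedge^jV,1)\,x^j=(1+x)^n.\]
Consider the universal $\bbC$-algebra over which $(1+x)^n$ factors into polynomials of degrees $\le m_a$ with constant term $1$. It has length $n!/\prod m_a!$, and its only point is $P_a=(1+x)^{m_a}$. Now
\[t_\tau-z_\tau=\sum_aa\,\bigl(t(V,e_a)-m_a\bigr)\]
comes from the maximal ideal of this algebra, and the proposition follows.
\end{proof}

\section{Local Shimura varieties and test functions}\label{sec:test}

\subsection{Test functions}\label{sec:testfn}
Fix a finite extension $E/F$ and a finite $W_E$-stable set $\Omega$ of conjugacy classes of minuscule cocharacters of $G$. In the applications $\Omega=\{-\mu\}$. Let $V=\bigoplus_{\lambda\in\Omega}r_\lambda$, with $W_E$ permuting the highest weight vectors, and let $z_\tau\in\fZ(G)$ be attached to $V$ as above. A Levi subgroup $M$ always carries the set $\Omega_M$ of $M$-classes contained in the classes of $\Omega$. The representation attached to $\Omega_M$ is the restriction of $V$, by \cite[Lemma 2.1.2]{Ko84}.

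Let $\Fl=\coprod_{\lambda\in\Omega}\mathrm{Gr}_{G,\lambda}$, a union of flag varieties over $C$. A point $y$ defines a modification $\cE_y$ of the trivial bundle. Let $\Fl^b$ be the locus where $\cE_y\cong\cE_b$; it is nonempty for finitely many $b$. If $T$ is a maximal torus and $\lambda\in X_*(T)$ lies in a class of $\Omega$, there is a $T$-fixed point $y_\lambda$. The bundle $\cE_{y_\lambda}$ is induced from the $T$-bundle of class $\lambda\in B(T)$, and the tangent space at $y_\lambda$ is $\bigoplus_{\langle\alpha,\lambda\rangle>0}\fg_\alpha$. A smooth representation $\rho$ of $G_b(F)$ defines a sheaf on $\Fl^b$, and we put
\[\sM_b(\rho)=R\Gamma_c(\Fl^b,\rho\,\delta_b^{1/2})(\tfrac12\dim\Fl),\]
with the twist taken componentwise. This is a complex of $G(F)\times W_E$-representations. For basic $b$ its Euler characteristic is that of $i_1^*T_Vi_{b!}\rho$. We recall three properties; see \cite[\S IX.3, \S IX.6]{FS} and \cite[Chapter 3]{RZ}.

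\begin{itemize}
\item[(M1)] For $K\subset G(F)$ open and pro-$p$, we have $\sM_b(\rho)^K=C_K\otimes^L_{G_b(F)}\rho$. Up to shifts and twists, $C_K$ is the compactly supported cohomology of the local Shimura variety of level $K$. It is a perfect complex of smooth $G_b(F)$-representations, also with integral coefficients.
\item[(M2)] Take $b$ decent and $r$ sufficiently divisible. The tower of local Shimura varieties, with its group actions, is defined over the unramified extension $E_r$ of $E$ with residue field $\bbF_{p^r}$. This model differs from the Weil descent datum by $a_b$. Thus $w\in W_{E_r}$ of degree $nr$ acts on $\sM_b(\rho)^K$ by $w'\otimes\rho(a_b)^n$, where $w'$ is the Galois action of this model on $C_K$.
\item[(M3)] Let $\chi$ be an unramified character of the maximal split quotient torus of $G$, viewed as a local system on $\Bun_G$. The Hecke operator of $\lambda$ commutes with twisting by $\chi$, except that the action of a Weil group element of degree $n$ is multiplied by $\chi(\lambda(p))^n$.
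\end{itemize}

\begin{defn}
For $\tau\in W_E$ and $f\in C_c^\infty(G(F))$, the \emph{test function} $\psi_b(\tau,f)\in\cI(G_b)$ is defined by
\[\tr\rho(\psi_b(\tau,f))=\Tr(\tau\times f\,|\,\sM_b(\rho^\vee)^\vee)\quad\text{for all $\rho$ of finite length.}\]
\end{defn}
It exists by (M1), as the Hattori--Stallings trace of an endomorphism of a perfect complex. We write $a\phi$ for the translate of a function $\phi$ by a central element $a$, so that $\mathrm{supp}(a\phi)=a\cdot\mathrm{supp}(\phi)$.

\begin{lem}\label{lem:bounded}
Fix $f$. The classes $a_b^{-\lfloor\deg\tau/r\rfloor}\psi_b(\tau,f)$, for $\tau\in W_E$, span a finite-dimensional space. If $\Phi\in W_E$ has degree $r$, then $n\mapsto a_b^{-n}\psi_b(\tau\Phi^n,f)$ is an exponential polynomial.
\end{lem}
\begin{proof}
The space $H^*(C_K)$ is a union of finite-dimensional Galois-stable subspaces, which come from quasi-compact open subsets defined over $E_r$. One of them generates $H^*(C_K)$ under $G_b(F)$. So the operators $w'$ of (M2) generate a finite-dimensional algebra of endomorphisms of $H^*(C_K)$. Traces depend only on the action on cohomology, and both claims follow.
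\end{proof}

We represent the classes in the lemma by functions in a fixed finite-dimensional space. Then $\psi_b(\tau,f)$ has acceptable support once $\deg\tau$ is large in terms of $f$.

\subsection{Descent and the vanishing property}
Let $L$ be a Levi subgroup of $G_b$. We say that $(b,L)$ \emph{comes from} a Levi subgroup $M$ of $G$ if, after $\sigma$-conjugation, $b$ is a basic element of $M(\breve F)$ and $L=M_b$.

\begin{prop}\label{prop:descent}
If $(b,L)$ comes from $M$, then $\psi_b(\tau,f)_L=\psi_b^M(\tau,f_M)$. If $(b,L)$ comes from no Levi subgroup of $G$, then $\psi_b(\tau,f)_L=0$.
\end{prop}

This is a Harris--Viehmann formula \cite{RV} at the level of traces. The filtration in Step 1 is the usual one on Hecke translates of geometric Eisenstein series \cite{BG}. Its relevance to this formula is explained in \cite{Ham,HI}.

\begin{proof}
By Lemma \ref{lem:bounded} and duality, it is enough to prove the following for $\deg\tau\neq0$ and $\sigma\in K(L)$. The trace of $\tau\times f$ on $\sM_b(i_L^{G_b}\sigma)$ equals its trace on $i_M^G\sM_b^M(\sigma)$ in the first case, and is zero in the second.

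As in \cite[\S6.5]{HKW}, we may assume that $\sigma$ has a lattice over the integers $\cO$ of a finite extension of $\bbQ_\ell$. Indeed, both traces are regular in families of induced unramified twists, and the families obtained from representations with a lattice span $K(L)$. To see the latter, use the Langlands classification to reduce to discrete series with central character of finite order. These occur in the functions on compact quotients by discrete subgroups \cite{BH}, so they have lattices.

Let $D$ be the maximal split quotient torus of $L$. Let $\Lambda$ be the localization of the group ring $(\cO/\ell^m)[X_*(D)]$ at its nilradical, and let $\chi:D(F)\to\Lambda^\times$ be the tautological character, $\chi(\lambda(p))=e^\lambda$. By (M1), the two traces for $\sigma\chi$ come from elements of $\cO[X_*(D)]$. Since $(\cO/\ell^m)[X_*(D)]$ injects into $\Lambda$, it suffices to compare them in $\Lambda$ for every $m$. So we may use \'etale sheaves with torsion coefficients.

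\emph{Step 1: a filtration.} Choose a parabolic $Q\subset G_b$ with Levi factor $L$. Let $\fn$ be the sum of $\fg_{<0}$ and the nilradical of $\mathrm{Lie}\,Q$. It defines a parabolic subgroup scheme $\cP\subset\mathrm{Aut}(\cE_b)$ over the curve, with constant Levi quotient $L$. Let $\cQ$ be the variety of parabolic subgroups of $G$ of this type. It is defined over $F$, but may have no rational point. A $\cP$-torsor is the same as a $G$-bundle $\cE$ with a section of $\cE\times^G\cQ$. We get maps
\[\Bun_G\xleftarrow{\ \mathsf p\ }\Bun_\cP\xrightarrow{\ \mathsf q\ }\Bun_L,\]
and $\mathsf p_!$ is defined by \cite[Theorem IV.4.2]{FS}. Let $j$ be the inclusion of the locus of trivial $L$-bundles. The bundle defined by $\fn$ has slopes $\ge0$. Hence the preimage of this locus is the classifying stack of the stabilizer of $\cP$ in the automorphism group of $\cE_b$. It maps to $\Bun_G^b$ with fiber $G_b(F)/Q(F)$. Put $\delta=|\det(\cdot|\fn)|=\delta_Q\delta_b$ and $A=j_!(\sigma\chi\delta^{1/2})$. Then
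\[\mathsf p_!\mathsf q^*A=i_{b!}\bigl(i_L^{G_b}(\sigma\chi)\,\delta_b^{1/2}\bigr).\]
By base change, $\sM_b(i_L^{G_b}(\sigma\chi))=R\Gamma_c(\cZ,\mathsf q^*A)(\frac12\dim\Fl)$, where $\cZ=\Fl\times_{\Bun_G}\Bun_\cP$.

Stratify $\cZ$ by the relative position of the parabolic reduction and the modification at the point of modification. The strata $\cZ_\lambda$ are indexed by the $L$-classes $\lambda$ in $\Omega$, and $W_E$ permutes them. On $\cZ_\lambda$ the modification is one of $\cP$-torsors, of type $\lambda$. So $\cZ_\lambda$ classifies a point of the space $Y$ of $\cP$-reductions of the trivial $G$-bundle, together with a point of the corresponding parabolic orbit in $\Fl$. This orbit is fibered over the flag variety of $(L,\lambda)$ in affine spaces of dimension $n_+$. Here $n_\pm$ is the number of roots $\alpha$ in $\fn$ with $\langle\alpha,\lambda\rangle=\pm1$. We obtain an equivariant filtration of $R\Gamma_c(\cZ,\mathsf q^*A)$ whose graded pieces are sums of the complexes
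\begin{equation}\label{eq:piece}
R\Gamma_c(Y,\mathsf q^*T_\lambda A)(-n_+)[-2n_+],
\end{equation}
where $T_\lambda$ is the Hecke operator of $L$ without shift or twist.

\emph{Step 2: discarding pieces.} Let $\Phi$ be a power of $\tau$ whose degree $n\neq0$ is sufficiently divisible. Say that a complex has \emph{slope} $\nu\in X_*(D)_\bbQ$ if each cohomology class is killed by a product of operators $\Phi^i-e^{in\nu}$ with $i\geq1$. Galois groups act with finite orbits on cohomology with finite coefficients, and $a_b$ has finite order on $\sigma/\ell^m$. So by (M2) the total complex has slope $\nu_b$. The stalks of $T_\lambda j_!(\sigma\delta^{1/2}/\ell^m)$ are admissible over a finite ring, so $\Phi$ acts on them with finite orbits. By (M3), and because $R\Gamma_c$ commutes with colimits, \eqref{eq:piece} has slope $\bar\lambda$, the image of $\lambda$ in $X_*(D)$.

For $\nu\ne\nu'$, the polynomials $x^i-e^{in\nu}$ and $x^{i'}-e^{i'n\nu'}$ are comaximal in $\Lambda[x]$. Invert all the operators $\Phi^i-e^{in\bar\lambda}$ with $\bar\lambda\ne\nu_b$. This commutes with $\tau\times f$ and kills the pieces with $\bar\lambda\neq\nu_b$. It changes neither the other pieces nor the total complex. So only the pieces with $\bar\lambda=\nu_b$ remain.

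\emph{Step 3: the remaining pieces.} For these, the line bundle $\det\fn$ has degree zero at every point of $Y$ in the support of $\mathsf q^*T_\lambda A$. Such a point is a map from the curve to $\cQ$ under which an ample line bundle has degree zero. The map is therefore constant, that is, a point of $\cQ(F)$. If $\cQ(F)=\emptyset$, all pieces vanish.

Otherwise choose $P=MN$ in $\cQ(F)$. Conjugating $(\cP,L)$ to $(P,M)$ over $\breve F$ shows that $(b,L)$ comes from $M$. Conversely, if $(b,L)$ comes from $M$, then $\cP$ is given by a rational parabolic with Levi factor $M$. Now $\cQ(F)=G(F)/P(F)$, so \eqref{eq:piece} is the unnormalized induction of
\[R\Gamma_c(\Fl_{M,\lambda}^b,\sigma\chi\delta_P^{1/2})(-n_+)[-2n_+].\]
By (M3), taking out $\delta_P^{1/2}$ normalizes the induction and adds the Tate twist $(n_+-n_-)/2$. The total twist is
\[\tfrac12\dim\mathrm{Gr}_{G,\lambda}-n_++\tfrac12(n_+-n_-)=\tfrac12\dim\mathrm{Gr}_{M,\lambda}.\]
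Finally $\Fl_{M,\lambda}^b$ is empty if $\bar\lambda\neq\nu_b$. So the remaining pieces add up to $i_M^G\sM_b^M(\sigma\chi)$, up to even shifts. Their invariants under open pro-$p$ subgroups are perfect, and we conclude by additivity of traces.
\end{proof}

\begin{defn}
A maximal torus $T\subset G_b$ is \emph{liftable} if there are an $F$-embedding $T\to G$, a cocharacter $\lambda\in X_*(T)$ in a class of $\Omega$, and a $T$-equivariant isomorphism $\cE_{y_\lambda}\cong\cE_b$.
\end{defn}

The following statement contains Theorem \ref{thm:vanishing-intro}.

\begin{thm}\label{thm:vanishing}
Let $\epsilon\in G_b(F)$ be semisimple with $O_\epsilon(\psi_b(\tau,f))\ne0$. Then every elliptic maximal torus $T$ of the connected centralizer of $\epsilon$ in $G_b$ is liftable.
\end{thm}
\begin{proof}
Let $L\subset G_b$ be the Levi subgroup in which $T$ is elliptic. By (H3), $\psi_b(\tau,f)_L\neq0$. By Proposition \ref{prop:descent}, $(b,L)$ comes from some $M$ and $\Fl_M^b\neq\emptyset$. Thus $\kappa_M(b)$ is the image of a class in $\Omega_M$. Being elliptic, $T$ transfers to $M$, and then $(b,T)$ is induced by some $\beta\in B(T)$. Choose $\lambda\in X_*(T)$ in the above class. The image of $\beta-\lambda$ in $B(M)$ is basic with trivial Kottwitz invariant, hence trivial. So $\beta-\lambda\in\ker(H^1(F,T)\to H^1(F,M))$. Twisting the embedding $T\to M$ by this class replaces $\beta$ by $\lambda$.
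\end{proof}

\subsection{Endoscopic transfer of the test functions}
For $(\gamma,\beta)$ corresponding to $(b,\epsilon)$ as in \S\ref{sec:isoc}, put
\[J_{\tau,f}(\gamma,\beta)=e(I_\beta)\,|D^{G_b}(\epsilon)|^{1/2}\,O_\epsilon(\psi_b(\tau,f)).\]
Let $(H,s,\eta)$ be an endoscopic triple for $G$, not necessarily elliptic, with $s\in Z(\hat H)^\Gamma$.

\begin{prop}\label{prop:transfer}
There are elements $f_\tau^H\in S\cI(H)$, for all $\tau\in W_E$, with the following properties.
\begin{enumerate}
\item Suppose that $\deg\tau$ is large in terms of $f$. Let $\gamma_H\in H(F)$ be strongly $G$-regular; if $G_{\rm der}$ is simply connected, $\gamma_H$ may be any $(G,H)$-regular semisimple element. If $\gamma_H$ corresponds to $\gamma\in G(F)$ with centralizer $I$, then
\[|D^H(\gamma_H)|^{1/2}SO_{\gamma_H}(f_\tau^H)=\Delta(\gamma_H,\gamma)\sum_{\beta\in B(I)_{\rm bas}}\langle\beta,s\rangle\,J_{\tau,f}(\gamma,\beta).\]
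If there is no such $\gamma$, then $SO_{\gamma_H}(f^H_\tau)=0$.
\item If $\Theta$ is a stable admissible virtual character of $H(F)$ and $\Phi$ has degree $r$, then $n\mapsto\Theta(f^H_{\tau\Phi^n})$ is an exponential polynomial.
\end{enumerate}
\end{prop}

\begin{proof}
We use the construction of \cite[\S6]{Sh10}. Consider a maximal torus $T\subset H$, an admissible embedding $T\to G$, and $\beta\in B(T)$ whose image $b$ has $\Fl^b\ne\emptyset$. Let $\nu=\nu_\beta$. The resulting pairs $(\nu,b)$, with $\nu$ taken up to $H(F)$-conjugacy, form a finite set.

For each pair, let $H_\nu$ and $M$ be the centralizers of $\nu$ in $H$ and in $G$. Then $\beta$ is basic in $M$ and $G_b=M_b$. The group $H_\nu$ is endoscopic for $M$, with transfer factor the restriction of $\Delta$. It is also endoscopic for $G_b$, with transfer factor
\[\Delta_b(\gamma_H,\epsilon)=\Delta(\gamma_H,\gamma)\langle\beta,s\rangle\]
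whenever $\gamma\in M(F)$ and $(\gamma,\beta)$ corresponds to $(b,\epsilon)$; see \cite[\S2]{Kal}. Let $\psi_b^{H_\nu}$ be the transfer of $\psi_b(\tau,f)$ for this factor. Let $P_\nu\subset H$ be the parabolic on which $\nu$ has nonnegative weights. We define
\begin{equation}\label{eq:def-fH}
f_\tau^H=\sum_{(\nu,b)}{}^tr_{P_\nu}\bigl(\psi_b^{H_\nu}\bigr),
\end{equation}
which makes sense in $S\cI(H)$ by (H2).

Transfer commutes with central translations up to a character, and $r_{P_\nu}\Theta$ is admissible. So (2) follows from Lemma \ref{lem:bounded}.

For (1), we may take all $\psi_b$ and $\psi_b^{H_\nu}$ with acceptable support. By (H1), the term $(\nu,b)$ contributes zero unless $\gamma_H$ is conjugate to an acceptable element of $H_\nu(F)$. In that case it contributes the normalized stable orbital integral of $\psi_b^{H_\nu}$ at this element. This equals
\[\sum_\epsilon\Delta_b(\gamma_H,\epsilon)\,e(G_{b,\epsilon})\,|D^{G_b}(\epsilon)|^{1/2}O_\epsilon(\psi_b),\]
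by the definition of transfer, and by \cite[Lemma 2.4.A]{LS} for singular elements. By Theorem \ref{thm:vanishing} the sum is zero unless $\gamma$ exists. If $\gamma$ exists, \S\ref{sec:isoc} identifies the classes $\epsilon$ with the $\beta\in B(I)_{\rm bas}$ that give the pair $(\nu,b)$. Summing over the pairs proves (1).
\end{proof}

\subsection{The stable transfer}
Now let $G$ be quasi-split and take the trivial triple $H=G$. Let $f^G\in S\cI(G)$ be the class of $f$.

\begin{lem}\label{lem:stable}
\begin{enumerate}
\item For each Levi subgroup $M$, we have $(f^G_\tau)_M=(f_M)^M_\tau$.
\item For $z\in\fZ(G)$, we have $(z*f)_\tau^G=z*f_\tau^G$.
\item There is an operator $Z_\tau$ on $S\cI_{\rm cusp}(G)$ such that $f^G_\tau=Z_\tau f^G$ for all $f\in\cI_{\rm cusp}(G)$. It commutes with $z_\tau$, and $(Z_\tau-z_\tau)^N=0$ for $N=(\dim V)!$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Let $\gamma\in M(F)$ be strongly $G$-regular, and elliptic in the Levi subgroup $M_0\subset M$. By Proposition \ref{prop:descent}, both $J_{\tau,f}(\gamma,\beta)$ and $J^M_{\tau,f_M}(\gamma,\beta)$ equal $J^{M_0}_{\tau,f_{M_0}}(\gamma,\beta)$. So (1) holds in large degree by Proposition \ref{prop:transfer}(1). It holds in all degrees by Proposition \ref{prop:transfer}(2) and (H2).

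(2) With $M$ as in \eqref{eq:def-fH}, Proposition \ref{prop:descent} gives $\psi_b(\tau,f)=\psi_b^M(\tau,f_M)$. So each term of \eqref{eq:def-fH} is a composite of four operations: a constant term, the transpose of a Hecke operator between basic strata of $\Bun_M$ (conjugated by duality), the transfer from $M_b$ to $M$, and the transpose of a Jacquet functor. Each commutes with $\fZ(G)$, by the spectral action and \S\ref{sec:center}.

(3) Let $f$ be cuspidal. By Proposition \ref{prop:descent}, $\psi_b(\tau,f)$ is zero for non-basic $b$ and cuspidal for basic $b$. For $\Theta\in\cS$ we therefore have
\[\Theta_1(f_\tau^G)=\sum_{b\ \rm basic}\Theta_b(\psi_b(\tau,f))=\bigl(t_{\tau^{-1}}\Theta^\vee\bigr)^\vee_1(f).\]
The space $\cS$ separates $S\cI_{\rm cusp}(G)$, and $z_{\tau^{-1}}(\pi^\vee)=z_\tau(\pi)$. Now apply Proposition \ref{prop:nilp}.
\end{proof}

\begin{prop}\label{prop:eigen}
Let $\Theta$ be a stable admissible virtual character of $G(F)$, and fix $\tau\in W_E$ and $R\in\bbC$. If $\Theta(f^G_\tau)=R\,\Theta(f)$ for all $f$, then $\Theta(z_\tau*f)=R\,\Theta(f)$ for all $f$.
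\end{prop}
\begin{proof}
By Lemma \ref{lem:stable}(2), the hypothesis passes to $z\Theta$ for every $z\in\fZ(G)$. Constant terms embed $F_iS\cI(G)/F_{i-1}S\cI(G)$ in $\bigoplus_MS\cI_{\rm cusp}(M)$, where $\dim A_M=i$. By Lemma \ref{lem:stable} and (H2), the map $f\mapsto f_\tau^G$ induces an operator $Z_\tau$ on this quotient. It commutes with $z_\tau$, and $(Z_\tau-z_\tau)^N=0$.

Suppose that $\Theta$ kills $F_{i-1}$. Then $\Theta\circ Z_\tau=R\Theta$ on the quotient, so $(R-z_\tau)^N\Theta$ kills $F_i$. By induction on $i$, a power of $R-z_\tau$ kills $\Theta$. Since $z_\tau$ acts by a scalar on each irreducible character, $(R-z_\tau)\Theta=0$.
\end{proof}

\section{Shimura varieties of Hodge type}\label{sec:global}

\subsection{Basic setup}
Until \S\ref{sec:stab}, $(\bbG,X)$ is any Shimura datum of Hodge type. We apply \S\ref{sec:test} to $G=\bbG_{\bbQ_p}$, $E=\bbE_\fp$ and $\Omega=\{-\mu\}$. For each $b\in B(G,-\mu)$ there is an Igusa variety $\Ig^b$. It is a perfect $k$-scheme with an action of $\cG_b=G_b(F)\times\bbG(\bbA_f^p)$, and it has the following known properties.

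\begin{itemize}
\item[(I1)] The quotients of $\Ig^b$ by small compact open subgroups of $\cG_b$ are perfections of smooth varieties, with finite \'etale transition maps. The tower is defined over $\bbF_{p^r}$, and $a_b$ acts as its Frobenius.
\item[(I2)] Let $\pi_{HT}:\Sh\to\Fl$ be the Hodge--Tate period map at infinite level, and let $y\in\Fl(C)$. An isomorphism $\cE_y\cong\cE_b$ identifies the $C$-points of good reduction in $\pi_{HT}^{-1}(y)$ with $\Ig^b(\cO_{C^\flat})$. This is equivariant for $\bbG(\bbA_f^p)$, and for the elements of $G(F)$ that fix $y$ and act on $\cE_b$ through $G_b(F)$.
\item[(I3)] (Mantovan's formula.) With $\phi_b=\delta_b^{-1/2}\psi_b(\tau,f_p)\otimes f^p$, we have
\[\Tr(\tau\times f_pf^p\,|\,H^*_\xi)=|\tau|^{-d/2}\sum_b\Tr\bigl(\phi_b\,|\,H_c^*(\Ig^b,\mathcal F_\xi)\bigr).\]
\item[(I4)] The stabilizer in $\cG_b$ of $x\in\Ig^b(k)$ is $\bbI_x(\bbQ)$, where $\bbI_x$ is the group of self-quasi-isogenies of the abelian variety at $x$ that preserve its tensors. The group $\bbI_x(\bbR)$ is compact modulo scalars. Let $\pi_x\in\bbI_x(\bbQ)$ be a sufficiently divisible power of Frobenius. Then $\bbI_{x,\bbQ_v}$ is the centralizer of $\pi_x$ in $\bbG_{\bbQ_v}$ for finite $v\ne p$, and in $G_b$ for $v=p$.
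\end{itemize}

Properties (I1), (I2) and the description of the stabilizer come from the construction of the Igusa stack and its fiber product diagram \cite[Theorem I]{DHKZ1}; see also \cite{GLX}. The last assertion of (I4) is Tate's theorem with $\bbG$-structure \cite[Theorem 6]{KMS}.

Property (I3) goes back to \cite{Man}, and in this generality it is obtained as follows. By \cite[Theorem IV and \S8.5]{DHKZ1}, $R\Gamma(\Sh)$ is filtered with graded pieces $R\Gamma_c(\Fl^b,R\Gamma(\Ig^b))$. One applies Poincar\'e duality on $\Sh$ and on $\Ig^b$. The formal neighborhoods in $\Ig^b$ are torsors under the identity component of $\mathrm{Aut}(\cE_b)$, so $G_b(F)$ acts on the orientation of $\Ig^b$ through $\delta_b$ \cite{HI}. The reference uses torsion coefficients. This suffices, because a lattice in $\mathcal F_\xi$ is trivial modulo $\ell^m$ at a finite level at $\ell$, and by (M1) all the traces can be computed modulo $\ell^m$.

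\subsection{Counting points}
Fix $f=f_pf^p$. In this subsection we assume that $\bbG_{\rm der}$ is simply connected, or that one component of $f^p$ has strongly regular support.

\subsubsection*{Kottwitz triples}
A \emph{Kottwitz triple} $(\gamma_0;\gamma,\beta)$ consists of:
\begin{itemize}
\item a semisimple $\gamma_0\in\bbG(\bbQ)$ that is elliptic over $\bbR$, taken up to stable conjugacy, with connected centralizer $\bbI_0$;
\item a conjugacy class $\gamma$ in $\bbG(\bbA_f^p)$ that is stably conjugate to $\gamma_0$;
\item a class $\beta\in B(\bbI_{0,F})_{\rm bas}$ whose image $b$ lies in $B(G,-\mu)$.
\end{itemize}
By \S\ref{sec:isoc} it determines a conjugacy class $g=(\epsilon,\gamma)$ in $\cG_b$. Its Kottwitz invariant $\alpha(\gamma_0;\gamma,\beta)$ is a character of the finite group
\[\fK(\bbI_0/\bbQ)=\Bigl(\bigcap_vZ(\hat\bbI_0)^{\Gamma_v}Z(\hat\bbG)\Bigr)/Z(\hat\bbG).\]
It is defined as in \cite[\S2]{Ko90}, as the sum of $\mathrm{inv}(\gamma_0,\gamma_v)$ at finite $v\ne p$, of $\beta$ at $p$, and of $\mu_h$ at $\infty$. Here $h\in X$ is any point factoring through $\bbI_{0,\bbR}$. Let $I_\infty$ be the inner form of $\bbI_{0,\bbR}$ that is compact modulo its center, and put $v(\gamma_0)=\vol(A_\bbG(\bbR)^\circ\backslash I_\infty(\bbR))$.

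We will use a standard count; see \cite[\S9]{Ko86} and \cite{Lab}. Let $\bbI$ be a connected reductive group, $t_0\in\bbI(\bbQ)$ a strongly regular elliptic element with centralizer $\bbT$, and $t\in\bbI(\bbA)$ stably conjugate to $t_0$. The number of rational conjugacy classes in the adelic class of $t$ is
\begin{equation}\label{eq:count}
\frac{\Tam(\bbI)}{\Tam(\bbT)}\sum_{\kappa\in\fK_\bbI(\bbT/\bbQ)}\langle\mathrm{inv}(t_0,t),\kappa\rangle,
\end{equation}
where $\fK_\bbI$ is formed with $\bbI$ in place of $\bbG$.

\subsubsection*{Fixed points on Igusa varieties}
For $g\in\cG_b$, the centralizer of $g$ acts on the fixed set $\Ig^b(k)^g$ with discrete stabilizers. A Haar measure on the centralizer therefore gives this set a volume.

\begin{lem}\label{lem:lefschetz}
If $\deg\tau$ is large in terms of $f$, then
\[\Tr\bigl(\phi_b\,|\,H_c^*(\Ig^b,\mathcal F_\xi)\bigr)=\sum_g\vol(\Ig^b(k)^g)\,O_g(\phi_b)\tr\xi(g_\ell),\]
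where $g$ runs over the semisimple conjugacy classes of $\cG_b$ that meet the support of $\phi_b$. For such $g$ we have $\Ig^b(k)^g=\coprod_i\bbI_i(\bbQ)\backslash\bbI_i(\bbA_f)$. Here each $\bbI_i$ is the centralizer of $g$ in some $\bbI_x$, and $\bbI_i(\bbA_f)$ is the full centralizer of $g$ in $\cG_b$.
\end{lem}
\begin{proof}
By Lemma \ref{lem:bounded} and (I1), $\phi_b$ acts by a combination of finitely many fixed Hecke correspondences, composed with a large power of Frobenius. By \cite[Theorem 2.3.2]{Var}, its trace is the sum of the naive local terms. We group the fixed points by $\cG_b$-orbits $\bbI_x(\bbQ)\backslash\cG_b$ and then by conjugacy classes in $\bbI_x(\bbQ)$, as in the Selberg trace formula. This gives the formula.

For the second claim, by (I4) it is enough to show that if $g\in\bbI_x(\bbQ)$, then a power of $\pi_x$ is a polynomial in $g$. We argue as in \cite{HT,Sh09}. Let $\chi,\chi'$ be weights of a maximal torus of $\bbI_x$ containing $g$ on the rational Dieudonn\'e module of the abelian variety. The set of weights is stable under $\mathrm{Gal}(\bar\bbQ/\bbQ)$. In large degree, the eigenvalues of $g$ on different slope spaces have different valuations. So if $\chi(g)=\chi'(g)$, then $\sigma\chi$ and $\sigma\chi'$ have the same slope for every $\sigma\in\mathrm{Gal}(\bar\bbQ/\bbQ)$. The ratio of Weil numbers $\chi(\pi_x)/\chi'(\pi_x)$ then has absolute value one at all places, and is a root of unity.
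\end{proof}

\begin{lem}\label{lem:regular}
Let $t=(t_p,t^p)\in\cG_b$, where $t_p$ is strongly $G$-regular and has liftable centralizer. Then $\Ig^b(k)^t$ is empty unless $t$ comes from a Kottwitz triple $(t_0;t^p,\beta)$. In that case let $\bbT$ be the centralizer of $t_0$. Then $\Ig^b(k)^t$ is a disjoint union of
\[\frac{\Tam(\bbG)}{\Tam(\bbT)}\sum_{\kappa\in\fK(\bbT/\bbQ)}\langle\alpha(t_0;t^p,\beta),\kappa\rangle\]
copies of $\bbT(\bbQ)\backslash\bbT(\bbA_f)$.
\end{lem}
\begin{proof}
Let $T$ be the centralizer of $t_p$, and choose $T\to G$ and $\lambda$ as in the definition of liftability. This makes $t$ an element of $\bbG(\bbA_f)$. By (I2), $\Ig^b(\cO_{C^\flat})^t$ is the set of $t$-fixed points of good reduction in $\pi_{HT}^{-1}(y_\lambda)$.

Identify $C$ with $\bbC$ over $\bbE$, so that $\Sh(C)=\bbG(\bbQ)\backslash X\times\bbG(\bbA_f)$. A point $[h,a]$ is fixed by $t$ if and only if $t_0=ata^{-1}$ is rational and fixes $h$. Then $h$ factors through the centralizer $\bbT$ of $t_0$. The point is special, so it has good reduction. By functoriality of $\pi_{HT}$ for $(\bbT,h)\to(\bbG,X)$, it lies over $y_\lambda$ exactly when $\mu_h=-\lambda$ under $\bbT_F\cong T$. This proves the first claim.

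For $t_0$ in the given stable class, the condition $\mu_h=-\lambda$ determines $h$. The requirement $h\in X$ selects exactly one $\bbG(\bbR)$-conjugacy class $t_\infty$ in the stable class, because the stabilizer of $\mu_h$ in the Weyl group is generated by reflections in compact roots. So the $\bbT(\bbA_f)$-orbits of fixed points correspond to the rational classes in the adelic class of $(t,t_\infty)$, and each has stabilizer $\bbT(\bbQ)$.

We may take the base point $t_0$ in the class $t_\infty$. This follows from the surjectivity of $H^1(\bbQ,\bbT_{\rm sc})\to H^1(\bbR,\bbT_{\rm sc})$ and the Hasse principle for $\bbG_{\rm sc}$. The terms of the Kottwitz invariant at $\infty$ and $p$ are then $-\lambda$ and $\beta=\lambda+\mathrm{inv}(t_0,t_p)$. Hence $\alpha(t_0;t^p,\beta)=\mathrm{inv}(t_0,(t,t_\infty))$, and \eqref{eq:count} gives the stated number of orbits.

In particular $\Ig^b(\cO_{C^\flat})^t$ has finite image at each finite level. So the closed subscheme of $t$-fixed points is profinite over $k$, and its $\cO_{C^\flat}$-points are its $k$-points.
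\end{proof}

\begin{lem}\label{lem:mass}
In Lemma \ref{lem:lefschetz}, suppose that $O_g(\phi_b)\neq0$. Then $\Ig^b(k)^g$ is empty unless $g$ comes from a Kottwitz triple $(\gamma_0;\gamma,\beta)$. In that case
\[\vol(\Ig^b(k)^g)=\frac{\Tam(\bbG)}{v(\gamma_0)}\sum_{\kappa\in\fK(\bbI_0/\bbQ)}\langle\alpha(\gamma_0;\gamma,\beta),\kappa\rangle.\]
\end{lem}
\begin{proof}
In each $\bbI_i$ choose a maximal torus $\bbT_i$ that is elliptic at $p$. It is liftable at $p$ by Theorem \ref{thm:vanishing}. Apply Lemma \ref{lem:regular} to an element of $\bbT_i(\bbQ)$ that is strongly $G$-regular at $p$. Comparing stabilizers, and using the Zariski density of rational points, identifies $\bbT_i$ with a maximal torus of $\bbG$ that is elliptic over $\bbR$. Since $g\in\bbT_i(\bbQ)$, it comes from a Kottwitz triple. The groups $\bbI_i$ and $\bbI_0$ have the same roots on $\bbT_i$. So they are inner forms of each other, compatibly with the local inner twistings.

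Now let $g$ come from a triple. If $\gamma_0$ is strongly regular, Lemma \ref{lem:regular} gives the result. In general we must compute $\sum_i\Tam(\bbI_i)=v(\gamma_0)\vol(\Ig^b(k)^g)$. Choose a maximal torus $\bbT\subset\bbI_0$ that is elliptic at $p$, at $\infty$, and wherever $\gamma_v$ is not conjugate to $\gamma_0$. Choose $t_0\in\bbT(\bbQ)$ strongly regular in $\bbG$. It transfers to an element $t$ of the centralizer of $g$ in $\cG_b$. It also transfers to a rational element of each $\bbI_i$, by \cite[Lemma 14.1]{Ko92b}.

By Theorem \ref{thm:vanishing}, Lemma \ref{lem:regular} applies to $t$. It shows that a point fixed by $t$ is fixed by $\bbT(\bbQ)$, hence by $g$. We count the orbits in $\Ig^b(k)^t$ by that lemma, and again by \eqref{eq:count} for the groups $\bbI_i$. There is only one real class in a stable class of $\bbI_i(\bbR)$, so we get
\[\Tam(\bbG)\sum_{\kappa\in\fK(\bbT/\bbQ)}\langle\alpha(t),\kappa\rangle=\sum_i\Tam(\bbI_i)\sum_{\kappa\in\fK_{\bbI_i}(\bbT/\bbQ)}\langle\mathrm{inv}_i(t_0,t),\kappa\rangle.\]
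Here $\alpha(t)$ is the invariant of the triple giving $t$.

Average this identity as $t_p$ runs over its stable class in $I_\beta$. The class is a torsor under $\mathfrak D=\ker(H^1(F,\bbT)\to H^1(F,I_\beta))$, which translates both invariants. As $\bbT$ is elliptic at $p$, the dual of $\mathfrak D$ is $\hat\bbT^\Gamma/Z(\hat\bbI_0)^\Gamma$. So on both sides only the $\kappa$ lying in $Z(\hat\bbI_0)$ survive. The right side becomes $\sum_i\Tam(\bbI_i)$. The left side becomes the sum over $\fK(\bbI_0/\bbQ)$, on which $\alpha(t)$ restricts to $\alpha(\gamma_0;\gamma,\beta)$.
\end{proof}

We combine (I3), the lemmas and \eqref{eq:disc}. The product of the Kottwitz signs is $1$ when $\alpha$ is trivial, so we obtain the following formula.

\begin{prop}\label{prop:count}
If $\deg\tau$ is large in terms of $f$, then $|\tau|^{d/2}\Tr(\tau\times f\,|\,H^*_\xi)$ equals
\[\Tam(\bbG)\sum_{\gamma_0}\frac{e(I_\infty)\tr\xi(\gamma_0)}{v(\gamma_0)}\sum_{\kappa\in\fK(\bbI_0/\bbQ)}\ \sum_{(\gamma,\beta)}\langle\alpha(\gamma_0;\gamma,\beta),\kappa\rangle\,e(\gamma)\,O_\gamma(f^p)\,\frac{J_{\tau,f_p}(\gamma_0,\beta)}{|D^G(\gamma_0)|_p^{1/2}}.\]
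Here $e(\gamma)$ is the product of the signs of the centralizers of the $\gamma_v$.
\end{prop}

\subsection{Stabilization}\label{sec:stab}
Assume now that $\bbG_{\rm der}$ is simply connected. Call an elliptic triple $(\bbH,s,\eta)$ \emph{relevant} if the elliptic maximal torus of $\bbG_\bbR$ comes from $\bbH_\bbR$, and if at each finite place some maximal torus of $\bbG$ comes from $\bbH$. Other triples contribute zero to all our formulas.

At $p$ we can write $s=s_0z$ with $s_0\in Z(\hat\bbH)^\Gamma$ and $z\in Z(\hat\bbG)$. As in \cite[\S7]{Ko90}, we define $(f_p)^H_\tau$ to be $\mu(z)^{-1}$ times the element given by Proposition \ref{prop:transfer} for $s_0$.

\begin{prop}\label{prop:stab}
If $\deg\tau$ is large in terms of $f$, then
\[\Tr(\tau\times f\,|\,H^*_\xi)=|\tau|^{-d/2}\sum_{(\bbH,s,\eta)}\iota(\bbG,\bbH)\,ST_e^\bbH\bigl((f_p)^H_\tau\,f^{p,H}f^H_\infty\bigr).\]
\end{prop}
\begin{proof}
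This is the argument of \cite[Theorem 7.2]{Ko90}, applied to Proposition \ref{prop:count}. For fixed $(\gamma_0,\kappa)$, the sum over $(\gamma,\beta)$ is a product of local factors. Let $(\bbH,s,\eta,\gamma_H)$ correspond to $(\gamma_0,\kappa)$, and insert the local transfer factors, whose product is $1$. The local factors become the stable orbital integrals at $\gamma_H$ of $f^{p,H}$, of $f_\infty^H$ and, by Proposition \ref{prop:transfer}(1), of $(f_p)_\tau^H$.

Conversely, suppose that these three integrals are nonzero at some $\gamma_H\in\bbH(\bbQ)$. Then $\gamma_H$ comes from $\bbG(\bbQ_v)$ for every $v$. At $p$, where Kottwitz uses that the group is quasi-split, we use the last sentence of Proposition \ref{prop:transfer}(1). Being elliptic at $\infty$, the element $\gamma_H$ then comes from some $\gamma_0\in\bbG(\bbQ)$. The passage from pairs $(\gamma_0,\kappa)$ to endoscopic data is \cite[Lemma 9.7]{Ko86}.
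\end{proof}

We can now state the precise form of Theorem \ref{thm:matching-intro}. Let $S_0$ be the set of primes $v\neq p$ at which $\bbG$ is not quasi-split. The closure of $\bbH(\bbQ)$ in $H(F)\times\prod_{v\in S_0}\bbH(\bbQ_v)$ is an open subgroup. Consider its elements whose components in $S_0$ are strongly $\bbG$-regular and come from $\bbG$. Let $\cU_H\subset H(F)$ be the projection of this set. It is open, and it equals $H(F)$ if $\bbH$ is relevant and satisfies weak approximation.

\begin{thm}\label{thm:matching}
Let $(\bbH,s,\eta)$ be relevant. For all $\tau\in W_E$ and $f_p\in C_c^\infty(G(F))$, the stable orbital integrals of
\[\mathcal D^H_\tau=(f_p)^H_\tau-z^H_\tau*f_p^H\]
vanish at all strongly regular elements of $\cU_H$.
\end{thm}

\subsection{Proof of the global results}
We assume Theorem \ref{thm:matching} here. Its proof in \S\ref{sec:proof} does not use this subsection.

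\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\gamma_H\in\bbH(\bbQ)$ be semisimple with $SO_{\gamma_H}(f^{p,H})\ne0$. By (H3), for each $v\in S_0$ it is a limit of strongly regular elements coming from $\bbG(\bbQ_v)$. Hence $\gamma_H\in\cU_H$. Since $\cU_H$ is open, Theorem \ref{thm:matching} and (H3) give $SO_{\gamma_H}(\mathcal D^H_\tau)=0$. So in Proposition \ref{prop:stab} we may replace $(f_p)_\tau^H$ by $z_\tau^H*f_p^H$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ss}]
Both $\Tr(\tau\times f\,|\,H^*_\xi)$ and $z_\tau^H*f_p^H$ are locally constant in $\tau$. Integrate Theorem \ref{thm:main} over the inertia coset of $\Phi^j$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:simple}]
The groups $\fK(\bbI_0/\bbQ)$ are trivial \cite[Lemma 2]{Ko92a}. So in Proposition \ref{prop:stab}, and hence in Theorem \ref{thm:main}, only the quasi-split inner form $\bbH=\bbG^*$ contributes. The center of $G$ is connected, so $G$ is a basic twist of $G^*$. By \S\ref{sec:center}, $z_\tau^{G^*}*f_p^{G^*}$ is a transfer of $z_\tau*f_p$. By \cite[Lemma 4.1]{Ko92a} and the definition of $a(\pi_f)$,
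\[\Tr(\tau\times f\,|\,H^*_\xi)=|\tau|^{-d/2}\sum_{\pi_f}a(\pi_f)\,z_\tau(\pi_p)\tr\pi_f(f)\]
in large degree. Both sides are exponential polynomials along $\tau\Phi^n$, so the identity holds for all $\tau$.
\end{proof}

\section{Proof of the matching theorem}\label{sec:proof}
In this section the prime varies. If $\tau$ lies in a Weil group at a prime $v$, then $z_\tau*f$ means convolution at $v$. All adelic functions are products of local ones.

We use the main theorem of \cite{KSZ} in the following form. Fix $f$. For almost all $v$, the formula of Theorem \ref{thm:main} holds for all large powers of a Frobenius element at $v$. Indeed, the test function of \cite[\S7]{Ko90} is the spherical function with Satake transform $|\tau|^{-d/2}z_\tau^H$, and $\varphi_\pi$ is the Satake parameter when $\pi$ is unramified. If $\bbG_{\rm der}$ is not simply connected, the formula of \cite{KSZ} involves $z$-extensions. In that case we use it only when the term of the quasi-split inner form is the sole contribution, and this term has the same shape.

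\subsection{The stable case}\label{sec:stablecase}
Let $(\bbG,X)$ be any datum of Hodge type, and let $q\ne\ell$ be a prime. Call $f_q$ \emph{simple} if it is supported on strongly regular elliptic elements and its orbital integrals are constant on stable classes. Any function with such support has the same stable orbital integrals as a simple one. For $f=f_qf^q$ with $f_q$ simple, put
\[S^\bbG(f,\xi)=\Tam(\bbG)\sum_{\gamma_0}\frac{\tr\xi(\gamma_0)}{v(\gamma_0)}\,SO_{\gamma_0}(f),\]
where $\gamma_0$ runs over the $\bbR$-elliptic stable classes in $\bbG(\bbQ)$.

If $\bbT$ is elliptic at $q$, then $\fK(\bbT/\bbQ)$ injects into its local analogue at $q$. So all $\kappa$-orbital integrals of $f$ with $\kappa\ne1$ vanish. Thus $S^\bbG(f,\xi)$ is, up to a constant, the geometric side of Arthur's $L^2$-Lefschetz formula \cite[Theorem 6.1]{Ar89}. The terms of proper Levi subgroups in that formula vanish because $f_q$ is cuspidal. It follows that
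\begin{equation}\label{eq:spectral}
f^q\mapsto S^\bbG(f_qf^q,\xi)\quad\text{is an admissible virtual character of }\bbG(\bbA_f^q).
\end{equation}
This uses only that $\bbG_\bbR$ has a maximal torus that is anisotropic modulo $A_\bbG$. So it also applies to relevant endoscopic groups.

\begin{prop}\label{prop:stablecase}
Let $f_q$ be simple, and let $p\nmid q\ell$ be a prime at which $\bbG$ is quasi-split. Then for all $\fp\mid p$ and all $\tau\in W_{\bbE_\fp}$,
\[\Tr(\tau\times f\,|\,H^*_\xi)=|\tau|^{-d/2}S^\bbG(z_\tau*f,\xi).\]
\end{prop}
\begin{proof}
Propositions \ref{prop:count} and \ref{prop:transfer}(1) give, in large degree,
\begin{equation}\label{eq:stable-count}
\Tr(\tau\times f\,|\,H^*_\xi)=|\tau|^{-d/2}S^\bbG\bigl((f_p)^G_\tau f^p,\xi\bigr).
\end{equation}
By \eqref{eq:spectral} and Proposition \ref{prop:transfer}(2), this holds for all $\tau$.

Fix $f^p$, and a finite set of primes $S\ni p,q,\ell$ outside which $f^p$ is the unit of the spherical Hecke algebra $\mathcal H^S$. By \eqref{eq:spectral} we can write
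\[S^\bbG(f_p\cdot(f^p*e),\xi)=\sum_ce(c)\,\Theta_c(f_p),\qquad e\in\mathcal H^S,\]
where $c$ runs over characters of $\mathcal H^S$ and $\Theta_c$ is an admissible virtual character of $G(F)$. At a given level at $p$, only finitely many $c$ occur. So any one of them can be isolated by a suitable $e$. In particular each $\Theta_c$ is stable.

Fix $c$ with $\Theta_c\neq0$, and let $e$ isolate $c$ at the level of $f_p$. The function $\sigma\mapsto\Tr(\sigma\times f_p(f^p*e)\,|\,H^*_\xi)$ is continuous on $\mathrm{Gal}(\bar\bbQ/\bbE)$. By \cite{KSZ}, for almost all places $w$ of $\bbE$ its value at $\Phi_w^j$ is
\[\Theta_c(f_p)\cdot|\Phi_w^j|^{-d/2}\tr r_{-\mu}(\varphi_c(\Phi_w^j)),\]
where $\varphi_c$ is the Satake parameter given by $c$. This holds for large $j$, hence for all $j$. Taking $f_p$ with $\Theta_c(f_p)=1$, we get a continuous function $R_c$ whose values at these elements are the second factor. By the Chebotarev density theorem, for every $f_p$ and every isolating $e$,
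\[\Tr(\sigma\times f_p(f^p*e)\,|\,H^*_\xi)=R_c(\sigma)\,\Theta_c(f_p)\quad\text{for all }\sigma.\]

Now take $\sigma=\tau$, and let $e$ also isolate $c$ at the level of $(f_p)_\tau^G$. Comparison with \eqref{eq:stable-count} gives
\[\Theta_c((f_p)^G_\tau)=|\tau|^{d/2}R_c(\tau)\,\Theta_c(f_p)\quad\text{for all }f_p.\]
By Proposition \ref{prop:eigen}, $\Theta_c((f_p)^G_\tau)=\Theta_c(z_\tau*f_p)$. Sum over $c$ and use \eqref{eq:stable-count} again.
\end{proof}

\subsection{Auxiliary Shimura varieties for an endoscopic group}
We return to the case where $\bbG_{\rm der}$ is simply connected, and fix a relevant triple $(\bbH,s,\eta)$. Call a semisimple element of $\bbG$ or $\bbH$ \emph{very regular} if the roots of $\bbG$ take pairwise distinct values on it. Such an element of $\bbH$ is strongly $\bbG$-regular, and its image in $\bbH_{\rm ad}$ is strongly regular.

Let $\bbE'$ be a number field, and consider a function defined on the local Weil groups in $\mathrm{Gal}(\bar\bbQ/\bbE')$ at all finite places not dividing $q\ell$. We say that it \emph{interpolates} if it is the restriction of a continuous $\bar\bbQ_\ell$-valued function on $\mathrm{Gal}(\bar\bbQ/\bbE')$.

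Let $\lambda$ be a weight of $r_{-\mu}$, viewed as a minuscule cocharacter of $\bbH$. Let $\bbE_\lambda$ be the field of definition over $\bbE$ of its $\bbH$-conjugacy class, and let $d_\lambda$ be the dimension of its flag variety. Let $z_{\tau,\lambda}$ be the element of the Bernstein center attached to the representation $r_\lambda$ of $\hat\bbH\rtimes W_{\bbE_\lambda}$.

\begin{lem}\label{lem:aux}
Let $h\in C_c^\infty(\bbH(\bbA_f))$, with $h_q$ supported on very regular elliptic elements, and let $\xi'$ be an algebraic representation of $\bbH$. Then $\tau\mapsto|\tau|^{-d_\lambda/2}S^\bbH(z_{\tau,\lambda}*h,\xi')$ interpolates over $\bbE_\lambda$.
\end{lem}
\begin{proof}
\emph{Step 1: removing the factors on which $\lambda$ is trivial.} Write $\bbH_{\rm ad}=\bbH_1\times\bbH_2$, where $\bbH_2$ is the product of the $\bbQ$-simple factors on which $\lambda$ is trivial. Let $\pi_2:\bbH\to\bbH_2$ be the projection and $\bbN=(\ker\pi_2)^\circ$. The representation $r_\lambda$ factors through the $L$-group of $\bbN$. By the functoriality recalled in \S\ref{sec:center}, $z_{\tau,\lambda}$ is convolution by the corresponding distribution on $\bbN$. So the support of $z_{\tau,\lambda}*h$ projects into the fixed compact set $\pi_2(\mathrm{supp}\,h)$. Hence the contributing classes lie over a finite set of stable classes $\gamma_2\in\bbH_2(\bbQ)$, independent of $\tau$. We treat each $\gamma_2$ separately.

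Let $\bbT_2$ be the centralizer of $\gamma_2$, a torus that is anisotropic over $\bbR$, and put $\bbH^+=\pi_2^{-1}(\bbT_2)$. This group is connected, reductive and quasi-split, with adjoint group $\bbH_1$. The group $\bbH_2$ acts on $\bbH$ by conjugation. It fixes $\bbN$ pointwise, and $\bbT_2$ fixes $\bbH^+$ pointwise. Therefore the stable classes of $\bbH$ over the class of $\gamma_2$ are the stable classes of $\bbH^+$ over the element $\gamma_2$.

Let $\mathcal C\subset(\bbT_2\backslash\bbH_2)(\bbA_f)$ be a compact open set containing all $y$ with $y^{-1}\gamma_2y\in\pi_2(\mathrm{supp}\,h)$. Let $\omega$ be the characteristic function of a compact open subset of $\bbT_2(\bbA_f)$ whose only rational point is $\gamma_2$. Define
\[h^+(x)=\omega(\pi_2(x))\int_{\mathcal C}h(y^{-1}xy)\,dy,\qquad x\in\bbH^+(\bbA_f).\]
Then $(z_{\tau,\lambda}*h)^+=z_{\tau,\lambda}*h^+$. For a maximal torus $\bbT\subset\bbH^+$ we have $\bbT\backslash\bbH=(\bbT\backslash\bbH^+)\times(\bbT_2\backslash\bbH_2)$, and stable orbital integrals are integrals over the adelic points of these varieties. So the part of $S^\bbH(z_{\tau,\lambda}*h,\xi')$ lying over $\gamma_2$ is a constant multiple of $S^{\bbH^+}(z_{\tau,\lambda}*h^+,\xi')$.

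\emph{Step 2: a Shimura datum.} An elliptic maximal torus $T_\infty$ of $\bbH^+_\bbR$ is isomorphic to one of $\bbG_\bbR$. Take $\lambda\in X_*(T_\infty)$, and let $x:\mathrm{Res}_{\bbC/\bbR}\bbG_m\to T_\infty$ have Hodge cocharacter $-\lambda$. It has the same weight homomorphism $w$ as $X$, and $T_\infty/w(\bbG_m)$ is anisotropic. Start from the inner form of $\bbH^+_\bbR$ that is compact modulo center, and twist it by $\mathrm{Ad}\,x(i)$. By \cite[\S2]{Ko86}, there is an inner form $\bbH'$ of $\bbH^+$ which is this group over $\bbR$ and is quasi-split at all primes other than $q$. Let $X'$ be the $\bbH'(\bbR)$-conjugacy class of $x$. Then $(\bbH',X')$ is a Shimura datum of dimension $d_\lambda$, with reflex field contained in $\bbE_\lambda$. Step 1 ensures that $x$ is nontrivial on every $\bbQ$-simple adjoint factor.

This datum is of Hodge type. Indeed, the weights of a symplectic representation defining $(\bbG,X)$ pair with all coroots of $\bbG$ to $0$ or $\pm1$ \cite[\S1.3]{Del}. The coroots of $\bbH'$ are among those of $\bbG$. So the same multiset of weights is the character of a sum of minuscule representations of $\bbH'$. This representation is faithful. A multiple of it is defined over $\bbQ$, because the two Galois actions on the weights differ by elements of the Weyl group of $\bbG$. Through $x$ it has type $\{(-1,0),(0,-1)\}$. Finally $\mathrm{Ad}\,x(i)$ is a Cartan involution of $\bbH'_\bbR/w(\bbG_m)$, and the similitude character of $\bbG$ is also a character of $\bbH'$. So the representation has a polarization \cite[1.1.18, 2.3.2]{Del}.

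\emph{Step 3.} Let $h'$ be equal to $h^+$ away from $q$, and let $h'_q$ be a simple function with the same stable orbital integrals as $h^+_q$. The strongly regular stable classes that are elliptic at $q$ and $\infty$ are the same for $\bbH'$ and $\bbH^+$ \cite[Lemma 14.1]{Ko92b}. By Proposition \ref{prop:stablecase} for $(\bbH',X')$,
\[|\tau|^{-d_\lambda/2}S^{\bbH^+}(z_{\tau,\lambda}*h^+,\xi')=\Tr\bigl(\tau\times h'\,|\,H^*_c(\Sh(\bbH',X'),\mathcal F_{\xi'})\bigr)\]
at every place not dividing $q\ell$. The right side is continuous on the global Galois group.
\end{proof}

\begin{prop}\label{prop:interp}
For $h$ as in Lemma \ref{lem:aux}, the function $\tau\mapsto|\tau|^{-d/2}ST_e^\bbH((z^H_\tau*h)f_\infty^H)$ interpolates over $\bbE$. Moreover $h^q\mapsto ST_e^\bbH(h_qh^qf_\infty^H)$ is an admissible virtual character.
\end{prop}
\begin{proof}
Let $\varphi_\xi$ be the discrete parameter of $\bbG_\bbR$ whose packet is $\xi$-cohomological. By \cite[\S7]{Ko90}, $f^H_\infty$ is a linear combination of stable pseudo-coefficients of the discrete parameters $\varphi$ of $\bbH_\bbR$ with $\eta\circ\varphi=\varphi_\xi$. Fix one such $\varphi$, and let $c$ be the similitude character. The elliptic torus of $\bbH(\bbR)$ is the product of $\bbR_{>0}$ and a compact connected torus. So the pseudo-coefficient has elliptic stable orbital integrals proportional to $v(\gamma)^{-1}\tr\xi'(\gamma)|c(\gamma)|^t$, for some algebraic $\xi'$ and some $t\in\bbC$.

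By the product formula we may move $|c|^t$ to the finite places. The second claim then follows from \eqref{eq:spectral}. For the first claim, this replaces $h$ by $h|c|^{-t}$ and twists $\eta$ by the parameter of $|c|^{-t}$. So it is enough to treat $|\tau|^{-d/2}S^\bbH(z_\tau^H*h,\xi')$, under the assumption that $\eta\circ\varphi_{\xi'}=\varphi_\xi$.

The restriction of $r_{-\mu}$ to $\hat\bbH$ is a multiplicity free sum of representations $r_\lambda$. By Clifford theory,
\begin{equation}\label{eq:clifford}
(r_{-\mu}\circ\eta)\,|\cdot|^{-d/2}=\bigoplus_\lambda\mathrm{Ind}_{\hat\bbH\rtimes W_{\bbE_\lambda}}^{\hat\bbH\rtimes W_\bbE}\bigl(r_\lambda\,|\cdot|^{-d_\lambda/2}\otimes\chi_\lambda\bigr),
\end{equation}
where $\lambda$ runs over Galois orbits of $\bbH$-classes and $\chi_\lambda$ is a Hecke character of $\bbE_\lambda$.

Each $\chi_\lambda$ is algebraic. Indeed, on $W_\bbC=\bbC^\times$ the exponents of $\varphi_\xi$ in any Galois conjugate of $r_{-\mu}$ lie in $d/2+\bbZ$. Those of $\varphi_{\xi'}$ in any conjugate of $r_\lambda$ lie in $d_\lambda/2+\bbZ$. So $\chi_\lambda$ has integral exponents at every archimedean place. Its $\ell$-adic avatar shows that $\chi_\lambda$ interpolates.

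The element $s$ acts by a scalar on each summand of \eqref{eq:clifford}. Indeed, $w\in W_\bbE$ conjugates $s$ to $sz_w$, where $z_w\in Z(\hat\bbG)$ is a locally trivial cocycle. The map $w\mapsto\mu(z_w)$ is then a locally trivial character, hence trivial.

Thus $|\tau|^{-d/2}z_\tau^H$ is a linear combination of the characters of the summands of \eqref{eq:clifford}. By the formula for an induced character, our function is a linear combination of the functions induced from
\[\tau\mapsto\chi_\lambda(\tau)\,|\tau|^{-d_\lambda/2}S^\bbH(z_{\tau,\lambda}*h,\xi').\]
These interpolate by Lemma \ref{lem:aux}, and induction preserves continuity.
\end{proof}

\subsection{End of the proof of Theorem \ref{thm:matching}}
Suppose that, for some prime $q\nmid p\ell$, the function $f_q$ is supported on very regular elliptic elements. Its transfers may be chosen with the same property, and only finitely many triples have $f^H\ne0$. By Proposition \ref{prop:interp}, the right side of the formula in Theorem \ref{thm:main} interpolates. So does the left side. By \cite{KSZ} the two sides agree at the large powers of almost all Frobenius elements, which are dense in $\mathrm{Gal}(\bar\bbQ/\bbE)$. Hence they agree on $W_{\bbE_\fp}$. Subtracting this identity from Proposition \ref{prop:stab} gives
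\begin{equation}\label{eq:difference}
\sum_{(\bbH,s,\eta)}\iota(\bbG,\bbH)\,ST_e^\bbH\bigl(\mathcal D^H_\tau\,f^{p,H}f_\infty^H\bigr)=0
\end{equation}
in large degree. By Propositions \ref{prop:interp} and \ref{prop:transfer}(2), the left side is an exponential polynomial along $\tau\Phi^n$. So \eqref{eq:difference} holds for all $\tau$. We may therefore fix $\tau$ and $f_p$ and let $f^p$ vary. We take $\xi$ trivial.

Fix a relevant triple. Choose $q\notin S_0\cup\{p,\ell\}$ unramified in a common Galois splitting field of $\bbG$ and $\bbH$, with Frobenius a complex conjugation. The triple is elliptic over $\bbR$, hence over $\bbQ_q$. There is no obstruction to weak approximation at $q$ or at $\infty$ \cite[\S3]{San}. So $\cU_H$ has a dense subset consisting of very regular $\gamma_H\in\bbH(\bbQ)$ that are elliptic at $q$ and $\infty$ and come from $\bbG(\bbQ_v)$ for all $v\neq p$. It suffices to prove $SO_{\gamma_H}(\mathcal D_\tau^H)=0$ for such $\gamma_H$.

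\emph{Case 1: $\gamma_H$ does not come from $G(F)$.} Let $L\subset H$ be the Levi subgroup in which $\gamma_H$ is elliptic. Then no strongly $G$-regular element of $L(F)$ comes from $G(F)$. Otherwise $A_L$ would transfer to $G$, and the torus of $\gamma_H$, being elliptic in $L$, would transfer to the centralizer of $A_L$ in $G$. Hence $(f_p^H)_L=0$, and so $(z_\tau^H*f_p^H)_L=0$ by \S\ref{sec:center}. Likewise $((f_p)_\tau^H)_L=0$. This holds in large degree by Proposition \ref{prop:transfer}(1), and in all degrees by Proposition \ref{prop:transfer}(2) and (H2). Thus $SO_{\gamma_H}(\mathcal D_\tau^H)=0$.

\emph{Case 2: $\gamma_H$ comes from $G(F)$.} Then it comes from some $\gamma_0\in\bbG(\bbQ)$. Let $\bbT$ be the centralizer of $\gamma_0$, and let $\kappa\in\fK(\bbT/\bbQ)$ be the image of $s$. Choose $f^{p,q}$ with nonzero $\kappa$-orbital integral at $\gamma_0$. The group $\fK(\bbT/\bbQ)$ injects into its analogue at $q$. So we can choose $f_q$, supported near the stable class of $\gamma_0$, whose $\kappa'$-orbital integral at $\gamma_0$ is nonzero exactly for $\kappa'=\kappa$.

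Only finitely many stable classes contribute to \eqref{eq:difference}. After shrinking the support of $f_q$, only those lying over $\gamma_0$ remain. By the choice of $f_q$ and \cite[Lemma 9.7]{Ko86}, they are the images of $\gamma_H$ under the automorphisms of the triple.

These classes contribute equally to \eqref{eq:difference}, because both terms of $\mathcal D^H_\tau$ are functorial for isomorphisms of endoscopic data. For $(f_p)^H_\tau$ this is clear from \eqref{eq:def-fH}. For $z_\tau^H*f_p^H$, such an isomorphism acts by an automorphism of $H$ and a twist by a character, and $\pi\mapsto\varphi_\pi$ respects both operations. It may also multiply $s$ by some $z\in Z(\hat\bbG)$. This multiplies both terms by $\mu(z)^{-1}$ and $f_\infty^H$ by $\mu(z)$.

Hence \eqref{eq:difference} reduces to
\[SO_{\gamma_H}(\mathcal D_\tau^H)\cdot SO_{\gamma_H}(f^{p,H})\cdot SO_{\gamma_H}(f^H_\infty)=0.\]
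The second factor is nonzero by construction. The third is a nonzero multiple of $\tr\xi(\gamma_0)=1$. So $SO_{\gamma_H}(\mathcal D^H_\tau)=0$. This proves Theorem \ref{thm:matching}, and with it Theorems \ref{thm:main} and \ref{thm:matching-intro}. \qed

\end{document}
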